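# Explicit Gabidulin codes are list decodable up to the Singleton bound in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Whether any Gabidulin code can be efficiently list decoded beyond half its minimum distance is a long-standing open problem. Known algorithms change the code, by folding it or by passing to a subcode. Over every finite field $\mathbb F_q$ and at every rate $R$, we give explicit evaluation points for which the Gabidulin code itself can be list decoded from a $1-R-\varepsilon$ fraction of rank errors. The list size is at most $\lceil 2/\varepsilon\rceil$, the extension degree is $O(n/\varepsilon^3)$, and the running time is a polynomial whose exponent does not depend on $\varepsilon$. For each list size $L$, our codes come within an additive $L$ of the generalized Singleton bound. The same points make the original Koetter–Kschischang subspace codes list decodable.

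## 1. Introduction

The rank weight $\operatorname{rk}(y)$ of $y\in\mathbb F_{q^m}^n$ is the dimension of the $\mathbb F_q$-span of its entries. Let $\alpha_1,\dots,\alpha_n\in\mathbb F_{q^m}$ be linearly independent over $\mathbb F_q$. The *Gabidulin code* [Del78, Gab85] of rate $R=k/n$ is

$$
\mathrm{Gab}_k(\alpha)=\Big\{(f(\alpha_1),\dots,f(\alpha_n)) : f(X)=\sum_{i<k}a_iX^{q^i},\ a_i\in\mathbb F_{q^m}\Big\}.
$$

Its minimum rank distance is $n-k+1$. The *Koetter–Kschischang (KK) code* [KK08] encodes the same $f$ by the subspace $\Gamma_f=\{(x,f(x)):x\in\langle\alpha_1,\dots,\alpha_n\rangle\}$.

Unique decoding corrects $(n-k)/2$ rank errors. With lists of size $L$, the generalized Singleton bound [ST20, GXYZ24] limits the radius to $\frac{L}{L+1}(n-k)$, up to rounding. Guo, Xing, Yuan and Zhang [GXYZ24, Open Problem 1.1] state the central question as follows:

> Are Gabidulin codes algorithmically or combinatorially list decodable beyond the unique decoding radius in the rank metric?

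### 1.1 Previous results

**Negative results.** The answer depends on the evaluation points. Wachter-Zeh [WZ13] proved exponential lower bounds on list sizes. Raviv and Wachter-Zeh [RW16] found Gabidulin codes whose lists are exponential immediately beyond half the distance.

**Algorithms for modified codes.** Mahdavifar and Vardy [MV12] approached relative radius $1-R$ with *folded* Gabidulin codes, with list size $q^{O(m/\varepsilon)}$. Guruswami and Xing [GX13] obtained small lists for randomized *subcodes* of Gabidulin codes evaluated on a subfield. Guruswami, Wang and Xing [GWX16] gave explicit subcodes with radius $1-R-\varepsilon$, extension degree $O(n/\varepsilon^2)$ and list size $q^{\mathrm{poly}(1/\varepsilon)}$. Other code families, with smaller radius but more nearly square matrices, appear in [XY18, LXY23].

**Combinatorial results for random codes.** Random Gabidulin codes with $m=O(Ln^2)$ meet the generalized Singleton bound [GXYZ24]. They approach radius $1-R$ with an order-optimal ratio $n/m$ [GXYZ25]. After an erratum, both results assume $q\ge n-k-1$; arbitrary base fields are treated in [RG26]. These results answer the combinatorial question. They concern random evaluation points and leave the algorithmic question open.

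### 1.2 New results

We answer the algorithmic question, with explicit codes. Let $p$ be the characteristic of $\mathbb F_q$. Call an algorithm *efficient* if it can be run both in deterministic time $\mathrm{poly}(n,p,\log q)$ and in Las Vegas time $\mathrm{poly}(n,\log q)$, with absolute exponents.

**Theorem 1.** *Let $q$ be a prime power. Let $n,k,e\ge1$ and $s\ge2$ be integers with*

$$\kappa:=k-1+(s-1)e<n.$$

*One can efficiently construct an integer $m\le1680\,sn\kappa/e$ and $\mathbb F_q$-independent points $\alpha_1,\dots,\alpha_n\in\mathbb F_{q^m}$ with the following properties.*

**(a)** *For every $1\le L\le s$, every $y\in\mathbb F_{q^m}^n$ and all distinct $x_0,\dots,x_L\in\mathrm{Gab}_k(\alpha)$,*

$$\sum_{j=0}^{L}\operatorname{rk}(y-x_j)\ \ge\ L(n-\kappa).$$

**(b)** *Given $y$, an efficient algorithm finds all codewords at rank distance less than $\frac{s}{s+1}(n-\kappa)$ from $y$. There are at most $s$ of them.*

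**(c)** *Given a subspace $W\subseteq\langle\alpha_1,\dots,\alpha_n\rangle\oplus\mathbb F_{q^m}$, an efficient algorithm finds a possibly empty $\mathbb F_q$-affine space of dimension at most $s-1$ that contains every message $f$ with*

$$\mathrm{ins}+s\cdot\mathrm{del}<s(n-\kappa).$$

*Here $\mathrm{ins}=\dim W-\dim(W\cap\Gamma_f)$ and $\mathrm{del}=n-\dim(W\cap\Gamma_f)$ count insertions and deletions.*

**Corollary 2.** *Let $R=k/n$ and $0<\varepsilon<1-R$. For every $q$ there are explicit, efficiently list decodable Gabidulin codes with the following parameters.*

| | Rank errors corrected | List size | Extension degree | Condition |
|---|---|---|---|---|
| (i) | $\frac{L}{L+1}(1-R-\varepsilon)n$ | $L$ | $O(L^2n/\varepsilon)$ | $2\le L\le\varepsilon n$ |
| (ii) | $(1-R-\varepsilon)n$ | $\lceil2/\varepsilon\rceil$ | $O(n/\varepsilon^3)$ | $n\ge6/\varepsilon^2$ |
| (iii) | fewer than $\frac{L}{L+1}(n-k-L+2)$ | $L$ | $O(Ln(k+L))$ | $2\le L\le n-k+1$ |

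For example, (iii) corrects $n-k-O(\sqrt n)$ rank errors in polynomial time with lists of size $O(\sqrt n)$. For fixed $L$ and $R$, the extension degrees in (i) and (iii) have optimal order for guarantee (a); see Section 7.

To our knowledge, these are the first Gabidulin codes of constant rate with a polynomial-time worst-case decoder beyond half the distance. They are also the first explicit rank-metric codes of any kind with radius $1-R-\varepsilon$ and list size $O(1/\varepsilon)$. In the Hamming metric, explicit codes with the trade-off (i) were obtained by Chen and Zhang [CZ25].

Part (c) has the same decoding condition as the subspace codes of [MV12], with $\kappa$ in place of $k-1$. It applies to the unmodified KK code, so the factor-$s$ loss in rate disappears. The list size drops from $q^{m(s-1)}$ to $q^{s-1}$.

### 1.3 The idea

Suppose the evaluation space $V$ lies in a subfield $K$, and let $\tau$ generate the Galois group over $K$. Guruswami and Xing [GX13] observed that $y,\tau y,\tau^2y,\dots$ agree with the conjugates of a codeword on one common subspace. Linear-algebraic interpolation [GW13, MV12] then gives an equation for the message. Its solution space is exponentially large, because homogeneous solutions can be composed on the right with linearized polynomials over $K$.

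We evaluate on $\psi(V)$ instead, where $\psi$ is the subspace polynomial of a space $Z$ with two properties.

- $Z$ is *almost* invariant under $\tau$. The first $s$ conjugates of $\psi$ therefore share almost all their roots, and interpolation still works.
- Elements of $K[\sigma]$, the linearized polynomials over $K$, yield essentially no other approximate symmetries of $Z$. This makes the solution space collapse.

For the second property we place $Z$ inside a space $\{v+zv^{q^h}\}$, of the shape used for Sidon spaces by Roth, Raviv and Tamo [RRT18]. The outcome is Theorem 4, which plays the role that the folded Wronskian plays in [GK16].

Finally, we show that nearby codewords are joint eigenvalues of a few computable matrices. This gives both the list-size bound and an algorithm with no exhaustive search.

## 2. Preliminaries

Let $F$ be a finite extension of $\mathbb F_q$, with algebraic closure $\overline F$. Dimensions are over $\mathbb F_q$ unless marked otherwise.

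We write linearized polynomials as elements of the skew polynomial ring $\mathcal R=F[\sigma]$, where $\sigma x=x^q\sigma$. The element $\sum g_i\sigma^i$ acts on $\overline F$ by $x\mapsto\sum g_ix^{q^i}$, and multiplication is composition. Degree always means degree in $\sigma$. The degree of a vector is the largest degree of an entry.

The ring $\mathcal R$ lies in the power series ring $F[[\sigma]]$, which lies in the division ring $F((\sigma))$. A power series with nonzero constant term is a unit of $F[[\sigma]]$, and the multiples of $\sigma^h$ form a two-sided ideal.

For $\theta\in\mathrm{Gal}(F/\mathbb F_q)$, let $g^\theta$ be the result of applying $\theta$ to the coefficients of $g$. This is an automorphism of each of these rings. For $g\in\mathcal R$ and $x\in F$ we have $\theta(g(x))=g^\theta(\theta x)$.

We use three standard facts; see [Ore33] for the first two.

**(F1) Roots.** The kernel of a nonzero $g\in\mathcal R$ on $\overline F$ has dimension at most $\deg g$, with equality if $g$ has nonzero constant term. Every subspace $Z\subseteq F$ has a *subspace polynomial* $\psi_Z$, monic of degree $\dim Z$ with kernel $Z$. It has nonzero constant term, and every $g\in\mathcal R$ vanishing on $Z$ lies in $\mathcal R\psi_Z$.

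**(F2) Linear algebra.** The ring $\mathcal R$ is a left and right Euclidean domain. One-sided ideals are principal, submodules of $\mathcal R^d$ are free, and $\mathcal R$ has a division ring of fractions. Ranks of matrices are taken over that division ring. A square matrix is singular if and only if it has a nonzero right kernel vector over $\mathcal R$, if and only if it has a nonzero left kernel vector over $\mathcal R$.

**(F3) Low-degree relations.** If $g,g'$ are nonzero of degree at most $D$, then $ug=u'g'$ for some nonzero $u,u'$ of degree at most $D$. Indeed, this is a left $F$-linear system with $2D+2$ unknowns and $2D+1$ equations.

Similarly, a $(d-1)\times d$ matrix with entries of degree at most $\kappa$ has a nonzero right kernel vector of degree at most $\Delta=(d-1)\kappa$. This system is right $F$-linear, and $d(\Delta+1)>(d-1)(\Delta+\kappa+1)$.

## 3. The construction

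Fix the parameters of Theorem 1, and note that $1\le e\le\kappa<n$. Put

$$h=4s\kappa+1,\qquad b=s-1+\lceil13s\kappa/e\rceil .$$

Let $a$ be the least power of $2$ with $a\ge2n$. Let $t$ be the least power of $5$ with $t\ge2b$. Set $m=3at$. Since $a<4n$, $t<10b$ and $b\le14s\kappa/e$, we have $m\le1680\,sn\kappa/e$. The integers $3,a,t$ are pairwise coprime, and $\gcd(h,a)=1$.

**Fields.** Put

$$F=\mathbb F_{q^m},\qquad K=\mathbb F_{q^{3a}},\qquad K_0=\mathbb F_{q^{at}},$$

so that $K\cap K_0=\mathbb F_{q^a}$. Let $\tau$ be the automorphism $x\mapsto x^{q^{3a}}$ of $\overline F$. Its fixed field is $K$, and it commutes with the action of $K[\sigma]$.

Choose $\gamma$ and $\xi$ with $\mathbb F_q(\gamma)=\mathbb F_{q^a}$ and $\mathbb F_q(\xi)=\mathbb F_{q^3}$. Choose a generator $\beta$ of a normal basis of $\mathbb F_{q^t}/\mathbb F_q$. By coprimality:

- $1,\xi,\xi^2$ is a basis of $F$ over $K_0$;
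- the elements $\gamma^i\tau^j(\beta)$, for $0\le i<a$ and $0\le j<t$, form a basis of $K_0$ over $\mathbb F_q$.

**The space $Z$.** Set

$$z=\xi+\gamma\xi^2\in K\setminus K_0,\qquad \eta=1+z\sigma^h\in K[\sigma].$$

Since $z\notin K_0$, the map $\eta(v)=v+zv^{q^h}$ is injective on $K_0$. Define

$$Z_j=\eta\big(\langle\gamma^i\tau^j(\beta):0\le i<e\rangle\big),\qquad Z=Z_0+\dots+Z_{b-1}.$$

Each $Z_j$ has dimension $e$, the sum $Z_0+\dots+Z_{t-1}$ is direct, and $\tau Z_j=Z_{j+1}$. As $t\ge2b$,

$$Z\subseteq\eta(K_0)\qquad\text{and}\qquad Z\cap\tau^bZ=0. \tag{1}$$

In particular $Z\cap K=0$, because $\tau$ fixes $K$.

**The evaluation points.** Let $\psi$ be the subspace polynomial of $Z$, and set

$$\boxed{\ \alpha_i=\psi(\gamma^{i-1}),\qquad 1\le i\le n.\ }$$

These points are independent, because $\psi$ is injective on $V:=\langle1,\gamma,\dots,\gamma^{n-1}\rangle\subseteq K$.

The construction is efficient. We have $s\le n$, so $m=O(n^3)$. Irreducible polynomials can be found deterministically in time polynomial in the degree, $p$ and $\log q$ [Sho90], or by random sampling. A normal basis of a given extension can be found in deterministic polynomial time [Len91]. Computing $\psi$ is linear algebra.

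**Words as maps.** Identify $y\in F^n$ with the $\mathbb F_q$-linear map $V\to F$ sending $\gamma^{i-1}$ to $y_i$. Rank weight becomes the rank of the map. The codeword of $f$ is $\hat f=(f\psi)|_V$.

**Conjugate codewords.** Let $\pi$ be the subspace polynomial of $Z'=Z_{s-1}+\dots+Z_{b-1}$. It is injective on $V$, and its degree is

$$\ell:=(b-s+1)e\ \ge\ 13s\kappa .$$

For $0\le i<s$, the polynomial $\psi^{\tau^i}$ vanishes on $\tau^iZ\supseteq Z'$. By (F1), $\psi^{\tau^i}=\phi_i\pi$ with $\deg\phi_i=(s-1)e$. Since $\tau$ fixes $V$ pointwise, for $\deg f<k$ and $0\le i<s$ we obtain

$$\tau^i\circ\hat f=(f^{\tau^i}\phi_i\,\pi)|_V,\qquad \deg(f^{\tau^i}\phi_i)\le\kappa. \tag{2}$$

Thus the first $s$ conjugates of our code lie in a single Gabidulin code of dimension $\kappa+1$, evaluated on $\pi(V)$.

## 4. The nonsingularity theorem

### 4.1 Rigidity of $\eta(K_0)$

For $i\ge0$ define the $\mathbb F_q$-space

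$$S_i=\{x\in\mathbb F_{q^a}:\ xz^{q^i}-x^{q^h}z\in K_0\}.$$

**Lemma 3.**

**(i)** *Each $S_i$ has dimension at most $1$, and $S_i=0$ unless $a\mid i$.*

**(ii)** *Let $c,c'\in K[\sigma]$ be nonzero of degree at most $D$, where $2D<h$, and let $c$ have nonzero constant term. Suppose a subspace $U\subseteq\overline F$ satisfies*

$$c(U),\,c'(U)\subseteq\eta(K_0),\qquad \dim c(U)>2(D+h).$$

*Then the power series $c'c^{-1}=\sum_i\mu_i\sigma^i$ has $\mu_i\in S_i$ for all $0\le i<h$.*

*Proof.* (i) Let $0\ne x\in S_i$. Then $z^{q^i}\in K_0+x^{q^h-1}z$. Since $z\notin K_0$, the value $x^{q^h-1}$ is determined by $i$. So the ratio of two nonzero elements of $S_i$ lies in $\mathbb F_{q^h}\cap\mathbb F_{q^a}=\mathbb F_q$.

Moreover, $K_0+K_0z$ is stable under $\sigma^i$. It therefore contains

$$z^{q^{3i}}-z=(\gamma^{q^{3i}}-\gamma)\,\xi^2 .$$

But $1,z,\xi^2$ are independent over $K_0$, so $\gamma^{q^{3i}}=\gamma$. Hence $a\mid3i$, and so $a\mid i$.

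(ii) Write $\mu=c'c^{-1}\in K[[\sigma]]$ and $\nu=\eta^{-1}\mu\eta=\sum_i\nu_i\sigma^i$. Let $\theta$ generate $\mathrm{Gal}(F/K_0)$. We show that $\theta$ fixes $\nu$, and then that it fixes $\mu$.

By (F3), choose nonzero $u,u'$ of degree at most $D$ with $uc'=u'c$. Then $\mu=u^{-1}u'$. Put $A=u\eta$ and $B=u'\eta$. These have degree at most $D+h$, and $\nu=A^{-1}B$.

For $x\in U$, write $c(x)=\eta(v)$ and $c'(x)=\eta(v')$ with $v,v'\in K_0$. Then $A(v')=B(v)$. Applying $\theta$ gives $A^\theta(v')=B^\theta(v)$.

By (F3), choose nonzero $w,w'$ of degree at most $D+h$ with $wA=w'A^\theta$. Eliminating $v'$ gives

$$(wB-w'B^\theta)(v)=0.$$

As $x$ varies, $v$ ranges over a space of dimension $\dim c(U)>2(D+h)$. By (F1), $wB=w'B^\theta$. Therefore

$$\nu=(wA)^{-1}(wB)=(w'A^\theta)^{-1}(w'B^\theta)=\nu^\theta .$$

Since $\eta\equiv1\pmod{\sigma^h}$, we have $\mu\equiv\nu\pmod{\sigma^h}$. So $\mu-\mu^\theta$ is divisible by $\sigma^h$, and hence so is

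$$u(\mu-\mu^\theta)c^\theta=u'c^\theta-u\,(c')^\theta .$$

The right side is a polynomial of degree at most $2D<h$, so it is zero. Thus $\mu=\mu^\theta$, and every $\mu_i$ lies in $K\cap K_0=\mathbb F_{q^a}$.

Finally, let $0\le i<h$ and compare the coefficients of $\sigma^{h+i}$ in $\mu\eta=\eta\nu$:

$$\mu_{h+i}+\mu_iz^{q^i}=\nu_{h+i}+z\,\nu_i^{q^h}.$$

Here $\nu_i=\mu_i$ and $\mu_{h+i},\nu_{h+i}\in K_0$. Hence $\mu_i\in S_i$. ∎

### 4.2 A Wronskian criterion

**Theorem 4.** *Let $1\le d\le s$, and let $f_1,\dots,f_d\in\mathcal R$ be $\mathbb F_q$-independent of degree less than $k$. Then the matrix*

$$H=\big(f_j^{\tau^i}\phi_i\big)_{0\le i<d,\ 1\le j\le d}$$

*is nonsingular.*

*Proof.* Multiplying each entry on the right by $\pi$ gives $G=\big((f_j\psi)^{\tau^i}\big)_{i,j}$, which has the same rank as $H$. Take a counterexample with $d$ minimal. Clearly $d\ge2$.

Let $G_0$ and $H_0$ consist of the first $d-1$ rows of $G$ and $H$. By minimality, both have rank $d-1$. By (F2), their right kernels in $\mathcal R^d$ are free of rank one:

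$$\ker G_0=\mathbf c\,\mathcal R,\qquad \ker H_0=\mathbf w\,\mathcal R .$$

Since $G$ is singular, $G\mathbf c=0$ as well. Write $\mathbf c=(c_1,\dots,c_d)^{\mathsf T}$, $D=\deg\mathbf c$ and $\Delta=(d-1)\kappa$. By (F3), $\deg\mathbf w\le\Delta$.

**Step 1: the $c_j$ are independent over $\mathbb F_q$.** Otherwise $\mathbf c=\Lambda\tilde{\mathbf c}$, where $\Lambda\in\mathbb F_q^{d\times d'}$ has rank $d'$, $1\le d'<d$, and $\tilde{\mathbf c}\neq0$. The $d'$ entries of $(f_1,\dots,f_d)\Lambda$ are independent. Their matrix of conjugates consists of the first $d'$ rows of $G\Lambda$, and it annihilates $\tilde{\mathbf c}$. This contradicts minimality.

**Step 2: normalizing $\mathbf c$.** The left ideal generated by the $c_j$ is $\mathcal Rg$ for some $g\ne0$. Then $\mathbf c=\mathbf c'g$ with $\mathbf c'\in\ker G_0=\mathbf c\mathcal R$, which forces $\deg g=0$. So $\sum_ju_jc_j=1$ for some $u_j\in\mathcal R$.

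It follows that the $c_j$ have no common nonzero root in $\overline F$, and that some $c_j$ has nonzero constant term. After reordering the $f_j$ and scaling $\mathbf c$ on the right, we may assume that $c_1$ has constant term $1$.

Apply $\tau^{-1}$ to the last $d-1$ equations of $G\mathbf c=0$. This gives $G_0\mathbf c^{\tau^{-1}}=0$, so $\mathbf c^{\tau^{-1}}=\mathbf c\lambda$ for some $\lambda\in\mathcal R$. Degrees show that $\lambda\in F$, and the constant term of $c_1$ shows that $\lambda=1$. Hence every $c_j$ lies in $K[\sigma]$ and commutes with $\tau$.

**Step 3: a large space that every $c_j$ maps into $Z$.** The vector $(\pi c_j)_j$ lies in $\ker H_0$, so it equals $\mathbf w\chi$ for some $\chi\in\mathcal R$. Comparing degrees gives $\deg\chi\ge\ell+D-\Delta$. Since $\pi c_1$ has nonzero constant term, so does $\chi$. Let $U$ be the kernel of $\chi$ on $\overline F$. By (F1),

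$$\dim U\ge\ell+D-\Delta,\qquad c_j(U)\subseteq Z'\subseteq Z\quad\text{for all }j. \tag{3}$$

**Step 4: $D\le2\Delta$.** Let $U_0=U\cap\ker c_1$. Since $\dim Z'=\ell$, (3) gives $\dim U_0\ge D-\Delta$. The space $\ker c_1$ is $\tau$-stable, so it contains both $U_0$ and $\tau^bU_0$.

If $x\in U_0\cap\tau^bU_0$, then $c_j(x)\in Z\cap\tau^bZ=0$ for every $j$, by (1). Step 2 then gives $x=0$. Therefore

$$2(D-\Delta)\le\dim\ker c_1\le D,$$

that is, $D\le2\Delta$.

**Step 5: the contradiction.** We now have $2D\le4(s-1)\kappa<h$ and

$$2(D+h)+\Delta\le5(s-1)\kappa+8s\kappa+2<13s\kappa\le\ell .$$

By (3), $\dim c_1(U)\ge\dim U-D\ge\ell-\Delta>2(D+h)$. Also $Z\subseteq\eta(K_0)$. So Lemma 3(ii) applies with $c=c_1$ and $c'=c_j$, for every $j$. The first $D+1$ coefficients of each series $c_jc_1^{-1}$ thus form a vector in $S_0\times\dots\times S_D$.

Since $D\le2(d-1)\kappa<(d-1)a$, at most $d-1$ integers in $[0,D]$ are multiples of $a$. By Lemma 3(i), the space $S_0\times\dots\times S_D$ has dimension at most $d-1$. So some nonzero $(\lambda_j)\in\mathbb F_q^d$ satisfies

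$$\Big(\sum_j\lambda_jc_j\Big)c_1^{-1}\equiv0\pmod{\sigma^{D+1}}.$$

Then $\sum_j\lambda_jc_j$ is divisible by $\sigma^{D+1}$ and has degree at most $D$. It is zero, contradicting Step 1. ∎

## 5. Interpolation

Identify $\langle\alpha_1,\dots,\alpha_n\rangle$ with $V$ through $\psi$. Then $\Gamma_f\subseteq V\oplus F$ is the graph of $\hat f$.

**Proposition 5.** *Let $W\subseteq V\oplus F$ be a subspace, and let $N$ be an integer with $(s+1)N>\dim W+s\kappa$. One can efficiently find a possibly empty $\mathbb F_q$-affine space of messages, of dimension at most $s-1$, that contains every $f$ with $\dim(W\cap\Gamma_f)\ge N$.*

*Proof.* If $N\le\kappa$, the hypothesis gives $\dim W<N$, so there is no such $f$. There is also none if $N>n$. Assume $\kappa<N\le n$.

Find $Q_*,Q_0,\dots,Q_{s-1}\in\mathcal R$, not all zero, with $\deg Q_*<N$ and $\deg Q_i<N-\kappa$, such that

$$Q_*(\pi(v))+\sum_{i<s}Q_i(\tau^iw)=0\qquad\text{for all }(v,w)\in W.$$

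It suffices to impose this on a basis of $W$. That gives $\dim W$ homogeneous $F$-linear equations in $N+s(N-\kappa)>\dim W$ unknowns, so a solution exists.

Suppose $\dim(W\cap\Gamma_f)\ge N$. By (2), the polynomial $Q_*+\sum_iQ_if^{\tau^i}\phi_i$ has degree less than $N$. It vanishes at $\pi(v)$ whenever $(v,\hat f(v))\in W$. Since $\pi$ is injective on $V$, (F1) gives

$$Q_*+\sum_{i<s}Q_i\,f^{\tau^i}\phi_i=0. \tag{4}$$

This is an $\mathbb F_q$-affine system in the $km$ coordinates of $f$. Output its solution set.

If $Q_0=\dots=Q_{s-1}=0$, then $Q_*\ne0$ and the set is empty. Otherwise, suppose the homogeneous system had $s$ independent solutions $f_1,\dots,f_s$. Then $(Q_0,\dots,Q_{s-1})$ would be a nonzero left kernel vector of their matrix $H$, contradicting Theorem 4. ∎

## 6. Nearby codewords are eigenvalues

Let $\mathcal H=\mathrm{Hom}_{\mathbb F_q}(V,F)$ be the space of words, which has dimension $n$ over $F$. By (F1), the map $g\mapsto(g\pi)|_V$ is an $F$-linear bijection from the polynomials of degree less than $n$ onto $\mathcal H$. Define

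$$\mathcal B=\{(g\pi)|_V:\deg g<\kappa\},\qquad \mathcal S=\mathcal H/\mathcal B .$$

Then $\dim_F\mathcal S=n-\kappa$. Write $[y]$ for the class of a word $y$ in $\mathcal S$. We regard $\mathrm{End}_{\mathbb F_q}(F)$ as an $F$-vector space, with scalars acting on values.

**Lemma 6.** *Let $1\le d\le s$, and let $f_1,\dots,f_d$ be $\mathbb F_q$-independent of degree less than $k$. Then the $F$-linear map*

$$\mathrm{End}_{\mathbb F_q}(F)\to\mathcal S^d,\qquad P\mapsto\big([P\circ\hat f_1],\dots,[P\circ\hat f_d]\big)$$

*is surjective.*

*Proof.* Let $\mathcal M\subseteq\mathcal R^d$ be the left module generated by the rows of $H$. By Theorem 4, these rows form a basis of $\mathcal M$, and they have degree at most $\kappa$. We first show, by the usual row reduction, that every vector in $\mathcal R^d$ is congruent modulo $\mathcal M$ to one of degree less than $\kappa$.

Among the bases $\mathbf h_1,\dots,\mathbf h_d$ of $\mathcal M$ whose degrees $\kappa_i$ are all at most $\kappa$, choose one minimizing $\sum\kappa_i$. Let $\mathbf v_i\in F^d$ be the coefficient of $\sigma^\kappa$ in $\sigma^{\kappa-\kappa_i}\mathbf h_i$.

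Suppose $\sum\lambda_i\mathbf v_i=0$ is a nontrivial relation over $F$. Choose $j$ with $\lambda_j\ne0$ and $\kappa_j$ as large as possible. Then

$$\sigma^{\kappa_j-\kappa}\sum_i\lambda_i\sigma^{\kappa-\kappa_i}\mathbf h_i$$

is an $\mathcal R$-combination of the $\mathbf h_i$ in which $\mathbf h_j$ has a nonzero constant coefficient. Its degree is less than $\kappa_j$. Replacing $\mathbf h_j$ by it contradicts minimality.

So the $\mathbf v_i$ form a basis of $F^d$. For every $N\ge\kappa$, the leading coefficient vectors of the $\sigma^{N-\kappa_i}\mathbf h_i$ then also form a basis. Any leading term of degree $N\ge\kappa$ can therefore be cancelled modulo $\mathcal M$, which proves the claim.

Now take an arbitrary element of $\mathcal S^d$, and write it as $\big([(g_j\pi)|_V]\big)_j$ with $g_j\in\mathcal R$. By the claim,

$$(g_1,\dots,g_d)=(u_0,\dots,u_{d-1})H+\mathbf r,\qquad \deg\mathbf r<\kappa,$$

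for some $u_i\in\mathcal R$. Put $P=\sum_iu_i\circ\tau^i$. By (2), $P\circ\hat f_j=\big((g_j-r_j)\pi\big)|_V$, which is congruent to $(g_j\pi)|_V$ modulo $\mathcal B$. ∎

**Proposition 7.** *Let $\mathcal A$ be an $\mathbb F_q$-affine subspace of $\mathrm{Gab}_k(\alpha)$ of dimension at most $s$, and let $y$ be a word. Then*

$$\sum_{x\in\mathcal A}\max\{0,\ n-\kappa-\operatorname{rk}(y-x)\}\ \le\ n-\kappa. \tag{5}$$

*All $x\in\mathcal A$ with $\operatorname{rk}(y-x)<n-\kappa$ can be found efficiently.*

*Proof.* The case of a single point is trivial. After translating $\mathcal A$ and $y$, assume $\mathcal A$ is a linear space with basis $\hat f_1,\dots,\hat f_d$.

A right inverse of the map in Lemma 6 gives $F$-linear maps $\Pi_1,\dots,\Pi_d:\mathcal S\to\mathrm{End}_{\mathbb F_q}(F)$ with

$$[\Pi_j(\zeta)\circ\hat f_i]=\delta_{ij}\,\zeta\qquad(\zeta\in\mathcal S).$$

Define $F$-linear operators $M_1,\dots,M_d$ on $\mathcal S$ by $M_j(\zeta)=[\Pi_j(\zeta)\circ y]$. For $\lambda\in\mathbb F_q^d$, consider the joint left eigenspace

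$$J_\lambda=\{\omega\in\mathrm{Hom}_F(\mathcal S,F):\ \omega\circ M_j=\lambda_j\omega\text{ for all }j\}.$$

Let $E_\lambda=y-\sum_i\lambda_i\hat f_i$. Since $\Pi_j(\zeta)$ is $\mathbb F_q$-linear,

$$(M_j-\lambda_j)\zeta=[\Pi_j(\zeta)\circ E_\lambda].$$

The word $\Pi_j(\zeta)\circ E_\lambda$ vanishes on $\ker E_\lambda$. The words vanishing there form an $F$-space of dimension $\operatorname{rk}E_\lambda$. So the images of all the $M_j-\lambda_j$ lie in one subspace of $\mathcal S$ of $F$-dimension at most $\operatorname{rk}E_\lambda$. Its annihilator lies in $J_\lambda$, and hence

$$\dim_FJ_\lambda\ \ge\ n-\kappa-\operatorname{rk}E_\lambda. \tag{6}$$

The sum of the spaces $J_\lambda$ is direct, whether or not the $M_j$ commute. Indeed, suppose $\sum_\lambda\omega_\lambda=0$ with $\omega_\lambda\in J_\lambda$. Group the terms by $\lambda_1$. Eigenspaces of one operator are independent, so each group sums to zero. Repeating with $\lambda_2,\dots,\lambda_d$ shows that every $\omega_\lambda$ is zero.

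Thus $\sum_\lambda\dim_FJ_\lambda\le n-\kappa$. Together with (6), this proves (5).

For the algorithm, compute the $\Pi_j$ and $M_j$ by linear algebra, and find the eigenvalues of each $M_j$ that lie in $\mathbb F_q$. After expanding the characteristic polynomial in an $\mathbb F_q$-basis of $F$, this is root finding over $\mathbb F_q$, which is efficient [Ber70].

Now intersect the eigenspaces of $M_1,M_2,\dots,M_d$ in turn, discarding zero intersections. At each stage the surviving spaces are independent, so there are at most $n$ of them. This finds every $\lambda$ with $J_\lambda\ne0$. By (6), these include every $\lambda$ with $\operatorname{rk}E_\lambda<n-\kappa$. Check the rank for each. ∎

### Proof of Theorem 1

**(a)** The codewords $x_0,\dots,x_L$ lie in an affine space of dimension at most $L\le s$. By (5),

$$(L+1)(n-\kappa)-\sum_j\operatorname{rk}(y-x_j)\le n-\kappa,$$

which is the claim.

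**(b)** Let $r$ be the largest integer below $\frac{s}{s+1}(n-\kappa)$, and let $W$ be the graph of $y$. Then $\dim W=n$ and $\dim(W\cap\Gamma_f)=n-\operatorname{rk}(y-\hat f)$. The integer $N=n-r$ satisfies $(s+1)N>n+s\kappa$.

Proposition 5 gives an affine space of dimension at most $s-1$ containing all codewords within distance $r$. Since $r<n-\kappa$, Proposition 7 finds them. By (a) with $L=s$, there are at most $s$.

**(c)** The condition $\mathrm{ins}+s\cdot\mathrm{del}<s(n-\kappa)$ is equivalent to

$$(s+1)\dim(W\cap\Gamma_f)>\dim W+s\kappa.$$

Apply Proposition 5 with the least admissible $N$. ∎

### Proof of Corollary 2

For (i), take $s=L$ and $e=\lfloor\varepsilon n/L\rfloor\ge\varepsilon n/(2L)$. Then $n-\kappa>(1-R-\varepsilon)n$ and $m=O(L^2n/\varepsilon)$.

For (ii), apply (i) with $\varepsilon/2$ in place of $\varepsilon$ and with $L=\lceil2/\varepsilon\rceil\le3/\varepsilon$. The relative radius is at least $1-R-\frac\varepsilon2-\frac1{L+1}>1-R-\varepsilon$.

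For (iii), take $s=L$ and $e=1$. ∎

## 7. The extension degree, and what remains open

The following bound adapts a pigeonhole argument of Alrabiah, Guruswami and Li [AGL24]. Rank-metric versions appear in [GXYZ24, GXYZ25]. We include the short proof in the form we need.

**Proposition 8.** *Let $1\le g\le n-k+1$. Suppose a Gabidulin code of length $n$ and dimension $k$ over $\mathbb F_{q^m}$ satisfies*

$$\sum_{j=0}^2\operatorname{rk}(y-x_j)>2(n-k+1)-g$$

*for every word $y$ and all distinct codewords $x_0,x_1,x_2$. Then $mg\ge(k-1)(n-k+1-g)$.*

*Proof.* Split the evaluation space as $V_0\oplus V_1$ with $\dim V_0=g$. The space $V_1$ has at least $q^{(k-1)(n-k+1-g)}$ subspaces of dimension $k-1$. Their subspace polynomials give distinct nonzero codewords. If the conclusion fails, two of these codewords, $x_1$ and $x_2$, agree on $V_0$.

Let $x_0=0$. Let $y$ equal $x_1$ on $V_0$ and vanish on $V_1$. Then $\operatorname{rk}(y)\le g$, and $\operatorname{rk}(y-x_j)\le n-k+1-g$ for $j=1,2$. The sum is at most $2(n-k+1)-g$, a contradiction. ∎

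Theorem 1(a) gives this hypothesis with $g=2(s-1)e+1$. Fix $s$ and a rate in $(0,1)$, and suppose $g\le(n-k)/2$. Then every Gabidulin code with guarantee (a) needs $m=\Omega(n^2/e)$, and our construction has $m=O(n^2/e)$.

Three questions remain open.

1. Our dependence on the list size is probably not optimal. In Corollary 2(ii) we use $m=O(n/\varepsilon^3)$. The subcodes of [GWX16] use $O(n/\varepsilon^2)$ with much larger lists, and the volume bound [Din15] requires only $\Omega(n/\varepsilon)$.
2. Corollary 2(iii) misses the generalized Singleton bound by an additive term below $L$. Meeting it exactly with explicit points is open.
3. Our method needs $m$ to be a large multiple of $n$, so it says nothing about square matrices.
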